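\documentclass[a4paper,11pt,reqno]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Poisson statistics at the bottom of the spectrum of the\\ continuous Anderson hamiltonian in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Anderson hamiltonian $-\Delta+\xi$, with $\xi$ a Gaussian white noise, on a two-dimensional box of side $L$ with periodic or Dirichlet boundary conditions. We show that the mean number of eigenvalues below $-E$ is equivalent to $C_*L^2E^{3/2-\rho/4\pi}e^{-\rho E}$ as $E\to\infty$, uniformly in $L\ge1$. Here $\rho$ is the mass of the cubic ground state $Q$, and $C_*$ is given by a regularized determinant. We deduce that, as $L\to\infty$, the lowest eigenvalues converge to a Poisson point process after an explicit centring, and that the eigenfunctions localize at independent uniform points with profile $Q$. This proves the behaviour expected by Allez and Chouk. It also settles in dimension two both conjectures of Hsu and Labb\'e, the first of which holds only after its centring is corrected by a multiple of $\log\log L$.
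\end{abstract}

\tableofcontents

\section{Introduction and main results}

This paper determines the limiting law of the lowest eigenvalues, and the shape of the corresponding eigenfunctions, of the random operator
\[
\mathscr H=-\Delta+\xi ,
\]
where $\xi$ is a real Gaussian white noise in dimension two. The operator acts on $L^2(U_L)$, where $U_L$ is either the torus $\T_L=\R^2/L\Z^2$ or the square $D_L=(0,L)^2$ with Dirichlet boundary conditions. Its lowest eigenvalues govern the long time behaviour of the parabolic Anderson model $\partial_tu=-\mathscr Hu$.

The definition of $\mathscr H$ requires a renormalization. Fix a smooth radial function $\theta\ge0$ of integral one, supported in the ball $B(0,1/4)$. Put $\theta_\eps=\eps^{-2}\theta(\cdot/\eps)$, $\xi_\eps=\theta_\eps*\xi$ and
\begin{equation}\label{eq:Heps}
\mathscr H_\eps=-\Delta+\xi_\eps+c_\eps,\qquad c_\eps=\frac1{2\pi}\log\frac1\eps+c_\theta .
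\end{equation}
We write $G$ for $(1-\Delta)^{-1}$ on $\R^2$ and for its kernel, and we choose the constant $c_\theta$ so that $c_\eps-\int G\,(\theta_\eps*\theta_\eps)\to0$. There is a self-adjoint operator $\mathscr H$ on $L^2(U_L)$ with discrete spectrum $\Lambda_1(U_L)\le\Lambda_2(U_L)\le\cdots$ such that the eigenvalues $\Lambda_k^\eps(U_L)$ of $\mathscr H_\eps$ converge in probability to $\Lambda_k(U_L)$, and the spectral subspaces converge in probability as well. This is due to Allez and Chouk \cite{AC} on the torus and to Labb\'e \cite[Theorem 1]{La} for both boundary conditions; see also \cite{CZ,GUZ,MZ}. We set $N(U,\lambda)=\#\{k:\Lambda_k(U)\le\lambda\}$.

The main spectral estimate of Allez and Chouk \cite[Theorem 1.7]{AC} says that $\Lambda_k(\T_L)/\log L$ has bounded moments and that, for fixed $L$, the left tail of $\Lambda_1$ lies between two exponentials. They expected localization and Poisson statistics as $L\to\infty$. Chouk and van Zuijlen \cite{CZ} then found the limit of $\Lambda_k(D_L)/\log L$. Hsu and Labb\'e \cite{HL} extended this first order result to $d\le3$, gave tail bounds that are sharp up to a factor $1+o(1)$ in the exponent, and stated precise conjectures on the fluctuations and on the eigenfunctions. Matsuda \cite{Ma} constructed the integrated density of states and found the logarithmic asymptotics of its tail. On the whole plane, spectral localization at low energies is the subject of a preprint of Ueki \cite{Ue}. Poisson statistics at the edge of the spectrum are known in dimension one \cite{DL} and for lattice models, see for instance \cite{BK,CLZ}. To our knowledge, for the two-dimensional white noise even the order of the fluctuations of $\Lambda_1$ had not been established.

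To state the results, let $Q$ be the unique positive radial solution in $H^1(\R^2)$ of $-\Delta Q+Q=Q^3$. The operator $\mathscr B=QGQ$ on $L^2(\R^2)$ is nonnegative and Hilbert--Schmidt. Its eigenvalues satisfy $\nu_1=1$ and $\nu_2=\nu_3=\frac13>\nu_4\ge\nu_5\ge\cdots$ (see Section \ref{sec:tools}). Define
\begin{gather*}
\rho=\int Q^2,\qquad \kappa=\int\big(\partial_1(Q^2)\big)^2,\qquad
\mathscr D=e^{-5/3}\prod_{j\ge4}\Big(\frac{1-\nu_j}{1-3\nu_j}\Big)^{1/2}e^{-\nu_j},\\
n(E)=C_*E^{\gamma}e^{-\rho E},\qquad \gamma=\frac32-\frac{\rho}{4\pi},\qquad C_*=\frac{\kappa\,\mathscr D}{4\pi^{3/2}\sqrt\rho}.
\end{gather*}
The product converges because $\sum\nu_j^2<\infty$. Numerically, $\rho\approx11.70$ and $\gamma\approx0.569$.

\begin{theorem}\label{th:tail}
For both boundary conditions, as $E\to+\infty$ and uniformly in $L\ge1$,
\[
\frac{\E N(U_L,-E)}{L^2n(E)}\longrightarrow1,\qquad
\frac{\PP(\Lambda_1(U_L)\le-E)}{1-\exp(-L^2n(E))}\longrightarrow1 .
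\]
In particular, the integrated density of states $\mathcal N(\lambda)=\lim_{L\to\infty}L^{-2}\E N(D_L,\lambda)$ satisfies $\mathcal N(-E)\sim n(E)$.
\end{theorem}

The second theorem describes the large volume limit. Set
\begin{equation}\label{eq:aL}
a_L=\frac1\rho\Big(2\log L+\gamma\log\Big(\frac2\rho\log L\Big)+\log C_*\Big),
\end{equation}
so that $L^2n(a_L)\to1$. Let $\varphi_k$ be a normalized eigenfunction for $\Lambda_k=\Lambda_k(U_L)$; it is continuous (see the appendix). Let $x_k\in[0,L)^2$ be a point where $|\varphi_k|$ is maximal, and choose the sign so that $\varphi_k(x_k)>0$.

\begin{theorem}\label{th:poisson}
For both boundary conditions and every $k\ge1$, the following holds as $L\to\infty$.
\begin{enumerate}
\item The family $\big(\rho(\Lambda_j+a_L),x_j/L\big)_{j\le k}$ converges in law to the first $k$ atoms, ordered by their first coordinate, of a Poisson point process on $\R\times[0,1]^2$ with intensity $e^s\,ds\,dx$. All moments of $\rho(\Lambda_k+a_L)$ converge to those of the limit.
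\item In probability,
\[
\frac1{\sqrt{a_L}}\,\varphi_k\Big(x_k+\frac{\cdot}{\sqrt{a_L}}\Big)\longrightarrow\frac Q{\sqrt\rho}\quad\text{in }L^2\cap L^\infty,\qquad
\frac1{a_L}\,\xi\Big(x_k+\frac{\cdot}{\sqrt{a_L}}\Big)\longrightarrow-Q^2
\]
where the second limit is in the sense of distributions. Here $\varphi_k$ is extended by zero outside $D_L$, or outside the period square centred at $x_k$.
\end{enumerate}
\end{theorem}

Thus $-\rho(\Lambda_1+a_L)$ is asymptotically Gumbel, and $\operatorname{Var}\Lambda_1\to\pi^2/(6\rho^2)$. Adding a constant $b$ to $c_\eps$ shifts the spectrum and multiplies $C_*$ by $e^{-\rho b}$.

\begin{remark}
Part 2 is the second conjecture of \cite{HL} for $d=2$, in a stronger topology. Their first conjecture is the Poisson limit with the centring $\tilde a_L$ defined by $\log\tilde a_L+2\log L=\rho\tilde a_L$. This centring is not correct. Indeed, the isoperimetric inequality $4\pi\|g\|_{L^2}^2\le\|\nabla g\|_{L^1}^2$ with $g=Q^2$, Proposition \ref{prop:Q}(a) and the Cauchy--Schwarz inequality give $8\pi\rho<4\rho^2$. The inequality is strict because $|\nabla Q|/Q$ is not constant. Hence $\gamma<1$, and $\rho(\tilde a_L-a_L)=(1-\gamma)\log\log L+O(1)$ diverges.
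\end{remark}

\begin{remark}
Tails of this form, with a ratio of determinants as prefactor, were predicted by non-rigorous instanton computations of Cardy \cite{Ca} and of Br\'ezin and Parisi \cite{BP}. We claim no priority for the form of $n(E)$ as a prediction, and we have not compared the normalizations of the constant.
\end{remark}

The proof has an analytic part (Section \ref{sec:analytic}) and a stochastic part (Section \ref{sec:stoch}). At energy $-E$, the noise can be mollified at a scale that is a negative power of $E$, outside an event much less likely than $e^{-\rho E}$. The problem then concerns the top eigenvalue of an operator that is linear in the noise. We show that this eigenvalue is large only when the noise is near a translate of one optimal potential, and we expand to second order there. The trace of the second order term diverges logarithmically. It cancels $c_\eps$ up to the factor $E^{-\rho/4\pi}$.

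Several tools are borrowed. The exponential change of unknown in Section \ref{sec:renorm} comes from Hairer and Labb\'e \cite{HaL} and was applied to quadratic forms in \cite{GUZ,MZ}; we use it one scale at a time. Translations are handled by the likelihood ratio identity of Siegmund and Yakir \cite{SY}. The division into boxes follows \cite{GK,CZ,HL}. Laplace asymptotics for a renormalized equation, in fixed volume and with a nondegenerate minimizer, were obtained by Friz and Klose \cite{FK}.

\begin{remark}
We do not treat dimension three. There the operator $K_\eta$ of Section \ref{sec:analytic} grows like a power of the cutoff instead of a logarithm, and our argument does not apply as it stands.
\end{remark}

\section{Comparison with dimension one}

This section is not used in the proofs. On an interval, the Riccati transform turns the eigenvalue problem into the study of a diffusion. It gives an exact formula for the integrated density of states \cite{FN}, from which
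\begin{equation}\label{eq:1d}
\mathcal N(-E)\sim\frac{\sqrt E}{\pi}\exp\Big(-\frac83E^{3/2}\Big).
\end{equation}
The same transform underlies the Gumbel law of McKean \cite{Mc}, the periodic tail asymptotics of \cite{CRR}, and the Poisson limit of Dumaz and Labb\'e \cite{DL}.

No such diffusion is available in the plane, but \eqref{eq:1d} provides a check on our constant. In Section \ref{sec:laplace} the tail appears as the product of a determinant and of
\[
\ell^d\,e^{-t^2\|Q^2\|_{L^2}^2/2}\,\Big(\frac{\kappa t^2}{2\pi}\Big)^{d/2}\big(2\pi t^2\|Q^2\|_{L^2}^2\big)^{-1/2},
\]
with $d=2$. For $d=1$ the corresponding quantities are $\ell=L\sqrt E$, $t=E^{3/4}$, $Q=\sqrt2/\cosh$, $\|Q^2\|_{L^2}^2=16/3$, $\kappa=64/15$ and $\nu_j=2/(j(j+1))$. The determinant needs no regularization and equals $\prod_{j\ge3}((1-\nu_j)/(1-3\nu_j))^{1/2}=\sqrt5$. The product is exactly $L$ times the right-hand side of \eqref{eq:1d}.

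\section{The cubic ground state and Gaussian estimates}\label{sec:tools}

We write $\|\cdot\|$ for the $L^2$ norm, $\|\cdot\|_p$ for the $L^p$ norm, and $\|u\|_{H^1}^2=\|u\|^2+\|\nabla u\|^2$. Constants $c,C>0$ may change from line to line and never depend on the size of the torus. Recall that Sobolev inequalities hold on $\T_L$ uniformly in $L\ge1$. The following facts are due to Weinstein \cite{We}, Lions \cite{Li} and Kwong \cite{Kw}; for (c) see also \cite[Section 2]{CGNT}.

\begin{proposition}\label{prop:Q}
\begin{enumerate}
\item[(a)] $Q$ is smooth, strictly radially decreasing, and decays exponentially with its derivatives. Moreover $\|\nabla Q\|^2=\rho$ and $\|Q\|_4^4=2\rho$.
\item[(b)] With $\sigma_0=(2\rho)^{-1/2}$, one has $\|u^2\|\le2\sigma_0\|u\|\|\nabla u\|$ on $H^1(\R^2)$. If $\|u_n\|_{H^1}^2\to2\rho$ and $\|u_n\|_4^4\to2\rho$, then $u_n\to Q$ in $H^1$ after translations and changes of sign.
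\item[(c)] The operator $1-\Delta-3Q^2$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1Q,\partial_2Q$.
\end{enumerate}
\end{proposition}

We have $\mathscr BQ^2=Q^2$ and $\mathscr B\,\partial_i(Q^2)=\frac13\partial_i(Q^2)$. By (c) and the Birman--Schwinger principle, all other eigenvalues of $\mathscr B$ are smaller than $\frac13$.

We use four standard facts about a white noise $\zeta$ on $\T_L$, $L\ge1$; see \cite{Bo,Ja,Si}.
\begin{enumerate}
\item[(G1)] If $\PP(\zeta\in\mathcal G)\ge\frac12$, then outside an event of probability at most $e^{-x^2/2}$ one can write $\zeta=\zeta_0+g$ with $\zeta_0\in\mathcal G$ and $\|g\|\le x$. In particular, functionals that are Lipschitz in $L^2$ directions have Gaussian concentration.
\item[(G2)] Let $F$ be a smooth stationary centred Gaussian field on $\T_L$ and $\eps\le1$. If $\operatorname{Var}(\eps^{|\alpha|}\partial^\alpha F)\le s^2$ for $|\alpha|\le2$, then $\PP(\|F\|_\infty>xs)\le CL^2\eps^{-2}e^{-cx^2}$. This follows from concentration and the embedding $H^2\subset L^\infty$ on squares of side $\eps$.
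\item[(G3)] If $X$ is in the second Wiener chaos, then $\PP(|X|>x(\E X^2)^{1/2})\le Ce^{-cx}$.
\item[(G4)] If $A$ is symmetric and trace class with $A\le1-c$, then
\[
\E e^{\frac12\langle\zeta,A\zeta\rangle}=e^{\frac12\tr A}\,{\det}_2(1-A)^{-1/2},
\]
where ${\det}_2(1-A)=\prod(1-\alpha_j)e^{\alpha_j}$, the product being over the eigenvalues of $A$. This determinant is continuous in the Hilbert--Schmidt norm, and $|\log{\det}_2(1-A)|\le C(c)\|A\|_{HS}^2$.
\end{enumerate}

Potentials will be measured in the norm
\[
[F]=\inf\{\|F_0\|_\infty+\|F_1\|_\infty:\ F=F_0+\dv F_1\}.
\]
By the Hahn--Banach theorem it is the dual of the norm $\max(\|g\|_1,\|\nabla g\|_1)$. It satisfies
\begin{equation}\label{eq:bracket}
\Big|\int Fu^2\Big|\le[F]\big(\|u\|^2+2\|u\|\|\nabla u\|\big),\qquad [fF]\le C\|f\|_{C^1}[F].
\end{equation}
Let $G_L=(1-\Delta)^{-1}$ on $\T_L$, so that $\xi_\eps=G_L\xi_\eps-\dv\nabla G_L\xi_\eps$. Summing Fourier series shows that $G_L\xi_\eps$ and $\nabla G_L\xi_\eps$ satisfy (G2) with $s^2=C|\log\eps|$. Hence, for $\eps\le\frac12$,
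\begin{equation}\label{eq:xinorm}
\PP([\xi_\eps]>x)\le CL^2\eps^{-2}\exp(-cx^2/|\log\eps|).
\end{equation}

\section{Schr\"odinger operator near the optimal potential}\label{sec:analytic}

This section is deterministic. We work on $\T_\ell$, we let $P$ denote convolution with $\theta_h$, and we consider the regime
\begin{equation}\label{eq:regime}
t\to\infty,\qquad t\le\ell\le t^{200},\qquad t^{-200}\le h\le t^{-2}.
\end{equation}
Limits are taken along arbitrary sequences satisfying \eqref{eq:regime}, so they are uniform in $\ell$ and $h$. All statements are for $t$ large. To compare with objects on $\R^2$, we identify $\T_\ell$ with $[-\ell/2,\ell/2)^2$ and extend functions, their derivatives and operators by zero. We write $g_y=g(\cdot-y)$.

For a bounded function $F$, set $K_F=G_\ell^{1/2}FG_\ell^{1/2}$ and let $\|F\|_*$ be its operator norm. The max-min values of this compact operator are
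\[
\mu_k(F)=\sup_{\dim\mathcal V=k}\ \min_{u\in\mathcal V\setminus\{0\}}\frac{\int Fu^2}{\|u\|_{H^1}^2}.
\]
They are $1$-Lipschitz for $\|\cdot\|_*$, and
\begin{equation}\label{eq:star}
\Big|\int Fu_1u_2\Big|\le\|F\|_*\|u_1\|_{H^1}\|u_2\|_{H^1},\qquad \|F\|_*\le C\min(\|F\|,[F]).
\end{equation}

\subsection{The variational problem on a large torus}

\begin{lemma}\label{lem:cc}
Suppose that $u\in H^1(\T_\ell)$ satisfies $\|u\|_{H^1}^2\to2\rho$ and $\liminf\|u\|_4^4\ge2\rho$. Then, after translations and changes of sign, $\nabla u\to\nabla Q$ in $L^2$ and $u\to Q$ in $L^p$ for $2\le p<\infty$.
\end{lemma}

\begin{proof}
Averaging over translations, we may assume that the integral of $|\nabla u|^2+u^2+u^4$ over the strip of width one along the boundary of the square is $O(1/\ell)$. Cut $u$ off in this strip. By Proposition \ref{prop:Q}(b), the result is $o(1)$-close in $H^1(\R^2)$ to some $\pm Q_y$. Since it vanishes outside the square, the distance from $y$ to the complement of the square diverges. It remains to translate by $-y$ on the torus. Convergence in $L^p$ follows by interpolation.
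\end{proof}

Let $\sigma=\max\{\|P(u^2)\|:\|u\|_{H^1(\T_\ell)}=1\}$. The maximum is attained, by compactness, at some $u\ge0$. Put
\[
q=u/\sigma,\qquad w=P(q^2),\qquad V=Pw\ge0 .
\]
The Euler--Lagrange equation and the normalization read
\begin{equation}\label{eq:EL}
(1-\Delta)q=Vq,\qquad \|w\|^2=\|q\|_{H^1}^2=\sigma^{-2}.
\end{equation}
For any $g\in H^1$ we have $\int Vg^2=\langle w,P(g^2)\rangle\le\|g\|_{H^1}^2$, with equality at $q$. Thus $\mu_1(V)=1$ exactly.

\begin{lemma}\label{lem:q}
We have $\|w\|^2=2\rho+o(t^{-2})$ and $\|q\|^2=\rho+O(1/t)$, and $q$ is bounded in every $H^k(\T_\ell)$. After a translation, which we fix from now on, $q\to Q$ in $L^2\cap L^4$, and $w\to Q^2$, $V\to Q^2$, $\nabla w\to\nabla(Q^2)$ in $L^2$. The matrix $\Gamma=(\langle\partial_iw,\partial_jw\rangle)$ tends to $\kappa\,\mathrm{Id}$, and
\begin{equation}\label{eq:sep}
\|w_y-w\|\ge c\min(|y|,1),\qquad y\in[-\ell/2,\ell/2)^2 .
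\end{equation}
\end{lemma}

\begin{proof}
Testing with a cutoff of $Q$ and using $\|Pg-g\|\le Ch^2\|g\|_{H^2}$ gives $\sigma\ge\sigma_0-O(t^{-4})$.

For the converse, fix on $\T_1$ finitely many smooth functions $\chi_j$ with $\sum\chi_j^2=1$, each supported in a disc of radius $\frac14$ and constant near the origin. Dilate them to $\T_\ell$. The localization error is
\[
\iota:=\sum_j\|\nabla(\chi_ju)\|^2-\|\nabla u\|^2=\int\sum_j|\nabla\chi_j|^2u^2\le C\ell^{-2}\int_{|x|\ge c\ell}u^2 .
\]
Put $a=(\|\nabla u\|^2+\iota)^{1/2}$ and $b=\|u\|$. Proposition \ref{prop:Q}(b) applied to each $\chi_ju$, followed by the Cauchy--Schwarz inequality, gives
\begin{equation}\label{eq:sigma}
\sigma\le\|u^2\|\le\sum_j\|(\chi_ju)^2\|\le2\sigma_0ab=\sigma_0\big(1+\iota-(a-b)^2\big).
\end{equation}
So $\sigma\to\sigma_0$, and Lemma \ref{lem:cc} applies to $q$. After the corresponding translation, $\iota=o(\ell^{-2})$. Now \eqref{eq:sigma} gives $\sigma=\sigma_0+o(t^{-2})$ and $a-b=o(1/t)$. These are the first two claims.

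By \eqref{eq:EL}, $\|q\|_{H^2}\le C\|q\|_6^3\le C$. The higher bounds follow by induction, since $H^k$ is an algebra for $k\ge2$. Together with Lemma \ref{lem:cc}, they give the stated limits. For small $|y|$, \eqref{eq:sep} follows from Taylor's formula and $\Gamma\to\kappa\,\mathrm{Id}$. For the other $y$, it follows from $\|w_y-w\|=\|Q_y^2-Q^2\|_{L^2(\R^2)}+o(1)$, which holds uniformly on the square.
\end{proof}

\begin{lemma}\label{lem:stab}
For every $\delta>0$ there is $c>0$ such that, if $\|g\|^2\le2\rho+2c$ and $\mu_1(Pg)\ge1-c$, then $\|g-w_y\|\le\delta$ for some $y$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $c\to0$ and $t\to\infty$. Choose $u$ with $\|u\|_{H^1}^2=2\rho$ and $\langle g,P(u^2)\rangle\ge2\rho-o(1)$. Then $\liminf\|u\|_4^4\ge2\rho$. By Lemma \ref{lem:cc}, $P(u^2)\to Q^2$ in $L^2$ after a translation. Expanding the square gives $\|g-P(u^2)\|^2\le o(1)$. Since $w\to Q^2$, this is a contradiction.
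\end{proof}

\subsection{Expansion to second order}

We first note that
\begin{equation}\label{eq:HS}
f\to Q\text{ and }g\to Q\text{ in }L^4\quad\Longrightarrow\quad\|fG_\ell g-\mathscr B\|_{HS}\to0 .
\end{equation}
Indeed, Young's inequality gives $\|fG_\ell g\|_{HS}\le C\|f\|_4\|g\|_4$, and likewise for $G$. This reduces the claim to $fG_\ell g\to fGg$ for fixed bounded $f,g$ with compact support. That holds because the difference of the kernels $G_\ell-G$ tends to zero locally uniformly.

Let $v=\sqrt V$. Then $v\to Q$ in $L^4$, since $|v-Q|^2\le|V-Q^2|$. The operator $K=K_V$ has the same nonzero eigenvalues as $vG_\ell v$, so $\mu_2(V)\to\frac13$. Hence the spectrum of $K$ consists of a subset of $[0,\frac12]$ and of the simple eigenvalue $1$, with eigenvector $\mathbf e=G_\ell^{-1/2}q$.

Let $\Pi$ be the orthogonal projection on $\mathbf e^\perp$, and $\Pi_1$ the one on the span of $\partial_1w,\partial_2w$. Set
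\[
T=G_\ell^{1/2}qP,\qquad A=2\,T^*\Pi(1-K)^{-1}\Pi T .
\]
The operator $T$ is smoothing, so $A$ is trace class. For a distribution $\zeta$ we write
\begin{equation}\label{eq:zab}
\eta=P\zeta,\qquad z=\langle\zeta,w\rangle,\qquad \sa=\tfrac12\langle\zeta,A\zeta\rangle\ge0,\qquad \sbb=\tfrac12\|\Pi_1\zeta\|^2 .
\end{equation}
By \eqref{eq:EL}, $Tw=\mathbf e$. Therefore
\begin{equation}\label{eq:orth}
\Pi Tw=0,\qquad \Pi_1w=0 .
\end{equation}

\begin{lemma}\label{lem:schur}
We have $\sa\le C\|\eta\|_*^2$. If $\|\eta\|_*\le\delta t$ with $\delta\le\frac14$, there is a number $\sa'$ with $|\sa'-\sa|\le4\delta\sa$ such that
\[
\mu_1(tV+\eta)\ge t\iff tz+\sa'\ge0 .
\]
\end{lemma}

\begin{proof}
We have $K_\eta\mathbf e=T\zeta$, which gives the first claim, and $\langle\mathbf e,K_\eta\mathbf e\rangle=z$. Put $H=t(1-K)-K_\eta$. Then $\mu_1(tV+\eta)\ge t$ if and only if $\langle\psi,H\psi\rangle\le0$ for some $\psi\ne0$. The compression $H_\perp$ of $H$ to $\mathbf e^\perp$ satisfies
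\[
0<(1-2\delta)t(1-K)\le H_\perp\le(1+2\delta)t(1-K).
\]
So we may take $\psi\in\mathbf e+\mathbf e^\perp$. On this set the minimum of $\langle\psi,H\psi\rangle$ is $-z-\sa'/t$, where $\sa'=t\langle\Pi T\zeta,H_\perp^{-1}\Pi T\zeta\rangle$. Inverting the last display gives the bound on $\sa'$.
\end{proof}

\begin{lemma}\label{lem:det}
We have $\|A\|_{HS}\le C$, $\tr A\le C\log t$, $A-\Pi_1\le1-c$, and
\[
e^{\frac12\tr(A-\Pi_1)}\,{\det}_2(1-A+\Pi_1)^{-1/2}=(\mathscr D+o(1))\,e^{\rho c_h},
\]
with $c_h$ as in \eqref{eq:Heps}.
\end{lemma}

\begin{proof}
Let $\phi$ be continuous, with $\phi(x)=1/(1-x)$ on $[0,\frac12]$ and $\phi(1)=-1$. Then $\Pi(1-K)^{-1}\Pi=1+K\phi(K)$. With $X=G_\ell^{1/2}v$ we have $K=XX^*$ and $K\phi(K)=X\phi(X^*X)X^*$. Hence
\begin{equation}\label{eq:A}
\tfrac12A=PqG_\ell qP+(PqG_\ell v)\,\phi(vG_\ell v)\,(vG_\ell qP).
\end{equation}
We use \eqref{eq:HS} and the strong convergence of $P$ to the identity. The first term tends to $\mathscr B$ in Hilbert--Schmidt norm, and the second tends to $\mathscr B^2\phi(\mathscr B)$ in trace norm. The limit of $A$ thus has the eigenvalue $0$ on $Q^2$ and the eigenvalues $2\nu_j/(1-\nu_j)$ for $j\ge2$. These equal $1$ for $j=2,3$, and by Lemma \ref{lem:q} the projection $\Pi_1$ converges to the projection on the corresponding eigenspace. So $A-\Pi_1$ converges in Hilbert--Schmidt norm to an operator whose nonzero eigenvalues are $2\nu_j/(1-\nu_j)<1$, $j\ge4$. Consequently $A-\Pi_1\le1-c$ and
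\[
{\det}_2(1-A+\Pi_1)^{-1/2}\to\prod_{j\ge4}\Big(\frac{1-\nu_j}{1-3\nu_j}\Big)^{1/2}e^{-\nu_j/(1-\nu_j)}.
\]
Since $c_h=O(\log t)$, Lemma \ref{lem:q} shows that the first term of \eqref{eq:A} has trace
\[
\int(\theta_h*\theta_h)(y)\,G_\ell(y)\,\langle q,q_y\rangle\,dy=(c_h+o(1))\big(\|q\|^2+O(h^2)\big)=\rho c_h+o(1).
\]
Also $\tr\mathscr B^2\phi(\mathscr B)=-1+\frac13+\sum_{j\ge4}\nu_j^2/(1-\nu_j)$ and $\tr\Pi_1=2$. Therefore
\[
\tfrac12\tr(A-\Pi_1)=\rho c_h-\frac53+\sum_{j\ge4}\frac{\nu_j^2}{1-\nu_j}+o(1),
\]
and the result follows.
\end{proof}

The last lemma evaluates the integral over translations
\[
J(\zeta)=\int_{\T_\ell}\exp\Big(t\langle\zeta,w_y-w\rangle-\frac{t^2}2\|w_y-w\|^2\Big)dy .
\]

\begin{lemma}\label{lem:J}
If $\|\eta\|_*\le\delta t$ with $\delta\le\frac14$, then $J\ge ct^{-2}e^{(1-C\delta)\sbb}$, with $c,C$ independent of $\delta$. Uniformly on $\{\|\eta\|_*\le t^{1/10}\}$,
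\[
J=(1+o(1))\,\frac{2\pi}{\kappa t^2}\,e^{\sbb}.
\]
\end{lemma}

\begin{proof}
Let $f(y)=\langle\zeta,w_y\rangle=\int\eta q_y^2$. By \eqref{eq:star} and Lemma \ref{lem:q}, $\|f\|_{C^2}\le C\|\eta\|_*$. With $\beta=\nabla f(0)$ we have $\sbb=\frac12\beta\cdot\Gamma^{-1}\beta$ and
\[
f(y)-f(0)=\beta\cdot y+O(\|\eta\|_*|y|^2),\qquad y\cdot\Gamma y-C|y|^3\le\|w_y-w\|^2\le y\cdot\Gamma y .
\]
In the first case the exponent in $J$ is at least $t\beta\cdot y-\frac{t^2}2(1+C\delta)\,y\cdot\Gamma y$. This function attains its maximum $\sbb/(1+C\delta)$ at a point of norm $O(\delta)$. Integrating over the ball of radius $1/t$ around that point gives the lower bound.

In the second case, for $|y|\le t^{-4/5}$ the exponent is $t\beta\cdot y-\frac{t^2}2y\cdot\Gamma y+o(1)$. This Gaussian has width of order $1/t$ and centre $O(t^{-9/10})$, so the region contributes $(1+o(1))2\pi t^{-2}(\det\Gamma)^{-1/2}e^{\sbb}$. For $|y|>t^{-4/5}$, put $d=\min(|y|,1)$. By \eqref{eq:sep} the exponent is at most $Ct^{11/10}d-ct^2d^2\le-c't^{2/5}$. This region contributes at most $\ell^2e^{-c't^{2/5}}=o(t^{-2})$.
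\end{proof}

\section{Bottom of the spectrum for the white noise potential}\label{sec:stoch}

We regard $D_L$ as a subset of any larger torus. As $\theta$ has compact support, this choice does not affect the law of the operator. For the same reason, the operators on squares at positive distance from each other are independent.

\subsection{Renormalization with a rate}\label{sec:renorm}

From now on $\eps$ and $\eps'$ are dyadic, that is, of the form $2^{-j}$. We write
\[
\mathcal E_\eps(u)=\int|\nabla u|^2+(\xi_\eps+c_\eps)u^2,\qquad \mathcal R_\eps(u)=\mathcal E_\eps(u)/\|u\|^2,\qquad M_\eps=\eps^{-1/30}.
\]

\begin{proposition}\label{prop:renorm}
There is $\eps_0>0$ with the following property. For $L\ge1$ and $\eps\le\eps_0$ there is an event $\Omega_\eps$ for the noise on $\T_L$, with $\PP(\Omega_\eps^c)\le L^2e^{-M_\eps}$, on which $[\xi_\eps]\le M_\eps$ and, for every $\eps'\le\eps$, there are smooth functions $S,R$ such that
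\begin{gather}
\xi_{\eps'}-\xi_\eps=\Delta S,\qquad \|S\|_\infty+[R]\le\eps^{1/3},\label{eq:S}\\
\mathcal E_{\eps'}(e^Su)=\int e^{2S}|\nabla u|^2+(\xi_\eps+c_\eps+R)u^2,\label{eq:form}\\
|\mathcal R_{\eps'}(e^Su)-\mathcal R_\eps(u)|\le\eps^{1/4}\big(1+|\mathcal R_\eps(u)|\big)\label{eq:rayleigh}
\end{gather}
for all nonzero $u\in H^1(\T_L)$. On this event $S$ converges uniformly as $\eps'\to0$.
\end{proposition}

\begin{proof}
The function $\theta_{1/2}-\theta$ is radial with mean zero. By Newton's theorem, $\omega=\frac1{2\pi}\log|\cdot|*(\theta_{1/2}-\theta)$ is smooth and supported in $B(0,1/4)$. For dyadic $\tau\le\eps$, let
\[
Y_\tau=\omega(\cdot/\tau)*\xi,\qquad Z_\tau=2Y_\tau\xi_\tau-|\nabla Y_\tau|^2+c_{\tau/2}-c_\tau .
\]
Then $\Delta Y_\tau=\xi_{\tau/2}-\xi_\tau$. The field $Z_\tau$ is centred, because
\[
2\langle\omega,\theta\rangle-\|\nabla\omega\|^2=\langle\omega,\theta+\theta_{1/2}\rangle=-\frac{\log2}{2\pi}.
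\]
It lies in the second chaos, has bounded variance, and its values at distance larger than $\tau$ are independent. Tile $\T_L$ by squares with side in $[\sqrt\tau,2\sqrt\tau]$. The average of $Z_\tau$ over a tile has variance $O(\tau)$.

Let $\Omega_\eps$ be the event that $[\xi_\eps]\le M_\eps$ and that, for every dyadic $\tau\le\eps$, all these averages are bounded in absolute value by $\sqrt\tau M_\tau^2$ and
\[
\|Y_\tau\|_\infty\le\tau M_\tau,\qquad\|\nabla Y_\tau\|_\infty\le M_\tau,\qquad\|\xi_\tau\|_\infty\le M_\tau/\tau .
\]
By (G2), (G3) and \eqref{eq:xinorm},
\[
\PP(\Omega_\eps^c)\le\sum_{\tau\le\eps}CL^2\tau^{-2}\exp(-cM_\tau^2/|\log\tau|)\le L^2e^{-M_\eps}.
\]
On $\Omega_\eps$ we have $\|Z_\tau\|_\infty\le CM_\tau^2$. The $L^1$ Poincar\'e inequality on each tile gives $|\int Z_\tau g|\le C\sqrt\tau M_\tau^2(\|g\|_1+\|\nabla g\|_1)$, that is, $[Z_\tau]\le C\sqrt\tau M_\tau^2$.

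Put $S_\tau=\sum_{\tau<\tau'\le\eps}Y_{\tau'}$. Then $\|S_\tau\|_\infty\le C\eps M_\eps$, $\|\nabla S_\tau\|_\infty\le CM_\tau$, and $S_\tau$ converges uniformly as $\tau\to0$. Integration by parts gives
\[
\mathcal E_\tau(e^{S_\tau}u)=\int e^{2S_\tau}|\nabla u|^2+W_\tau u^2,\qquad W_\tau=e^{2S_\tau}\big(\xi_\tau+c_\tau-\Delta S_\tau-|\nabla S_\tau|^2\big),
\]
and $W_\eps=\xi_\eps+c_\eps$. Dropping the index $\tau$ from $S$ and $Y$, we compute
\begin{align*}
W_{\tau/2}-W_\tau={}&e^{2S}\Big(e^{2Y}\big(\xi_\tau+c_{\tau/2}-|\nabla Y|^2\big)-\xi_\tau-c_\tau+(e^{2Y}-1)|\nabla S|^2\Big)\\
&-\dv\big(e^{2S}(e^{2Y}-1)\nabla S\big).
\end{align*}
By Taylor's formula, the large bracket equals $Z_\tau+O(\tau M_\tau^3)$ in $L^\infty$. The vector field is $O(\tau M_\tau^2)$. By \eqref{eq:bracket}, $[W_{\tau/2}-W_\tau]\le C\sqrt\tau M_\tau^3=C\tau^{2/5}$. Summing over $\tau$ proves \eqref{eq:S} and \eqref{eq:form}, with $S=S_{\eps'}$ and $R=W_{\eps'}-W_\eps$.

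Finally, \eqref{eq:bracket} gives
\begin{equation}\label{eq:coercive}
\big|\mathcal E_\eps(u)-\|\nabla u\|^2\big|\le\tfrac12\|\nabla u\|^2+4M_\eps^2\|u\|^2 .
\end{equation}
So $\|u\|_{H^1}^2\le CM_\eps^2(1+|\mathcal R_\eps(u)|)$ when $\|u\|=1$. By \eqref{eq:S} and \eqref{eq:form}, the left-hand side of \eqref{eq:rayleigh} is then at most $C\eps^{1/3}M_\eps^2(1+|\mathcal R_\eps(u)|)$. As $\eps^{1/3}M_\eps^2=\eps^{4/15}$, this proves \eqref{eq:rayleigh}.
\end{proof}

Multiplication by $e^S$ preserves $H^1_0$ of every square. We apply the min-max principle to \eqref{eq:rayleigh} and let $\eps'\to0$. If $U$ is $\T_L$ or a square in it, then almost surely on $\Omega_\eps$, for all $k$ and $\eps'\le\eps$,
\begin{equation}\label{eq:compare}
\max\big(|\Lambda_k^{\eps'}(U)-\Lambda_k^\eps(U)|,\ |\Lambda_k(U)-\Lambda_k^\eps(U)|\big)\le\eps^{1/4}\big(1+|\Lambda_k^\eps(U)|\big).
\end{equation}
With \eqref{eq:coercive}, this gives $N(\T_L,0)\le CL^2M_\eps^2$ on $\Omega_\eps$, and $\Lambda_k(D_1)\le C_kM_\eps^2$ if $D_1\subset\T_L$. Since $\eps\le\eps_0$ is arbitrary,
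\begin{equation}\label{eq:apriori}
\E[N(\T_L,0)^2]\le CL^6,\qquad \E[\max(\Lambda_k(D_1),0)^p]<\infty\quad\text{for all }k,p\ge1 .
\end{equation}

\subsection{Tail estimate for the mollified potential}\label{sec:laplace}

In this subsection $\zeta$ is a white noise on $\T_\ell$, we are in the regime \eqref{eq:regime}, and we use the notation \eqref{eq:zab}. Define the events
\[
\mathcal A=\{\mu_1(\eta)\ge t\},\qquad\mathcal O_y(\delta)=\{\|\eta-tV_y\|_*\le\delta t\},\qquad\mathcal G=\{\|\eta\|_*\le t^{1/10}\}.
\]
By \eqref{eq:xinorm} and \eqref{eq:star},
\begin{equation}\label{eq:G}
\PP(\mathcal G^c)\le\exp(-t^{1/10}).
\end{equation}

\begin{lemma}\label{lem:rough}
For every $\delta>0$ there is $c>0$ such that, for $t$ large,
\[
\PP\Big(\mathcal A\setminus\bigcup_y\mathcal O_y(\delta)\Big)\le e^{-(\rho+c)t^2},\qquad\PP(\mu_2(\eta)\ge t)\le e^{-(\rho+c)t^2}.
\]
\end{lemma}

\begin{proof}
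By (G1) and \eqref{eq:G}, outside an event of probability at most $e^{-(\rho+c)t^2}$ we have $\zeta=\zeta_0+tg$ with $\|P\zeta_0\|_*\le t^{1/10}$ and $\|g\|^2\le2\rho+2c$. On $\mathcal A$ this forces $\mu_1(Pg)\ge1-t^{-9/10}$. If $c$ is small, Lemma \ref{lem:stab} provides $y$ such that
\[
\|\eta-tV_y\|_*\le t^{1/10}+Ct\|g-w_y\|\le\delta t .
\]
The second bound follows from the first, because $\mu_2(\eta)\le\frac34t$ on $\mathcal O_y(\frac14)$.
\end{proof}

\begin{proposition}\label{prop:sharp}
In the regime \eqref{eq:regime}, $\PP(\mu_1(\eta)\ge t)=(C_*+o(1))\,\ell^2\,t\,e^{-\rho t^2+\rho c_h}$.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$, to be chosen in Step 3.

\emph{Step 1: choice of a centre.} Let $f(y)=\langle\zeta,w_y\rangle$, and consider the random probability density $\pi_y=e^{tf(y)}/\int e^{tf}$ on $\T_\ell$. Put
\[
I=\int_{\T_\ell}\E[\pi_y;\mathcal A\cap\mathcal O_y(\delta)]\,dy .
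\]
Let $\delta'$ be a small multiple of $\delta^2$, and suppose that $\mathcal O_{y_0}(\delta')$ holds. Then, uniformly in $y$,
\[
f(y)=\int\eta q_y^2=t\|w\|^2-\frac t2\|w_y-w_{y_0}\|^2+O(\delta't).
\]
If $\mathcal O_y(\delta)$ fails, then $\|V_y-V_{y_0}\|_*\ge\delta/2$, so $\|w_y-w_{y_0}\|\ge c\delta$. Restricting the denominator of $\pi_y$ to $B(y_0,1/t)$, we get $\pi_y\le Ct^2e^{-c\delta^2t^2}$ for these $y$. Their total $\pi$-mass is therefore $o(1)$. Lemma \ref{lem:rough}, applied with $\delta'$, yields
\begin{equation}\label{eq:PI}
0\le\PP(\mathcal A)-I\le o(1)\,\PP(\mathcal A)+e^{-(\rho+c)t^2}.
\end{equation}

\emph{Step 2: change of measure.} By translation invariance, $I=\ell^2\E[\pi_0;\mathcal A\cap\mathcal O_0(\delta)]$. We apply the Cameron--Martin formula with the shift $\zeta\mapsto\zeta+tw$. Since $\langle w,w_y-w\rangle=-\frac12\|w_y-w\|^2$, the shift turns $\pi_0$ into $1/J$. Hence
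\begin{equation}\label{eq:CM}
I=\ell^2e^{-t^2\|w\|^2/2}\,I',\qquad I'=\E\big[e^{-tz}J^{-1};\ \mu_1(tV+\eta)\ge t,\ \|\eta\|_*\le\delta t\big].
\end{equation}
By Lemma \ref{lem:q}, $e^{-t^2\|w\|^2/2}\sim e^{-\rho t^2}$.

\emph{Step 3: domination.} By Lemmas \ref{lem:schur} and \ref{lem:J}, the integrand of $I'$ is at most $Ct^2X$, where
\[
X=\exp\big((1+C\delta)\sa-(1-C\delta)\sbb\big).
\]
By Lemma \ref{lem:det}, we can fix $\delta>0$ and $p>1$ such that $p\big((1+C\delta)A-(1-C\delta)\Pi_1\big)\le1-c$. This operator has bounded Hilbert--Schmidt norm and trace $O(\log t)$, so (G4) gives $\E X^p\le t^C$. By H\"older's inequality and \eqref{eq:G},
\begin{equation}\label{eq:negl}
\E[X;\mathcal G^c]=O(t^{-10}).
\end{equation}

\emph{Step 4: Gaussian integration.} On $\mathcal G$, Lemma \ref{lem:schur} applies with $t^{-9/10}$ in place of $\delta$. It gives $\sa\le Ct^{1/5}$ and $|\sa'-\sa|\le t^{-1/2}$. By Lemma \ref{lem:J} and \eqref{eq:negl}, $I'$ lies between the two quantities
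\[
(1+o(1))\frac{\kappa t^2}{2\pi}I_\pm+O(t^{-8}),\qquad I_\pm=\E\big[e^{-tz-\sbb};\ tz+\sa\ge\pm t^{-1/2},\ \sa\le t^{1/2}\big].
\]
Here \eqref{eq:negl} was used twice: to restrict $I'$ to $\mathcal G$, and then to replace $\mathcal G$ by the larger event $\{\sa\le t^{1/2}\}$.

By \eqref{eq:orth}, $z$ is independent of $(\sa,\sbb)$. It is centred Gaussian with variance $\|w\|^2$. Uniformly for $|s|\le2t^{1/2}$,
\[
\E[e^{-tz};tz\ge-s]=\frac{e^s}{t\|w\|\sqrt{2\pi}}\int_0^\infty e^{-x}e^{-(x-s)^2/(2t^2\|w\|^2)}dx\sim\frac{e^s}{t\sqrt{4\pi\rho}} .
\]
We take $s=\sa\mp t^{-1/2}$ and remove the condition $\sa\le t^{1/2}$ by \eqref{eq:negl}. Then (G4) and Lemma \ref{lem:det} give
\[
I_\pm\sim\frac{\E e^{\sa-\sbb}}{t\sqrt{4\pi\rho}}\sim\frac{\mathscr De^{\rho c_h}}{t\sqrt{4\pi\rho}} .
\]
The error terms are negligible because $c_h\ge0$. Thus $I'\sim C_*te^{\rho c_h}$, and we conclude by \eqref{eq:CM} and \eqref{eq:PI}.
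\end{proof}

\subsection{Tail of the minimal eigenvalue}

Given a large $E$, let $\eps=\eps(E)$ be the largest dyadic number not exceeding $E^{-60}$. Then $E^2\le M_\eps\le2E^2$. For $1\le L\le2E^3$ and $|E'-E|\le1$, set
\begin{equation}\label{eq:scaling}
t^2=E'+c_\eps,\qquad\ell=tL,\qquad h=t\eps,\qquad\zeta=-t^{-1}\xi(\cdot/t).
\end{equation}
Then $\zeta$ is a white noise on $\T_\ell$, and \eqref{eq:regime} holds. For $\tilde u=u(\cdot/t)$ we have
\begin{equation}\label{eq:BS}
\mathcal E_\eps(u)+E'\|u\|^2=\|\tilde u\|_{H^1}^2-t^{-1}\int\eta\tilde u^2 .
\end{equation}
So $\Lambda_k^\eps(\T_L)\le-E'$ if and only if $\mu_k(\eta)\ge t$. Since $c_h=c_\eps-\frac1{2\pi}\log t$, Proposition \ref{prop:sharp} and Lemma \ref{lem:rough} give
\begin{equation}\label{eq:moll}
\begin{aligned}
\PP(\Lambda_1^\eps(\T_L)\le-E')&\sim C_*L^2t^{3-\rho/2\pi}e^{-\rho E'}\sim L^2n(E'),\\
\PP(\Lambda_2^\eps(\T_L)\le-E')&\le e^{-(\rho+c)E}.
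\end{aligned}
\end{equation}

We also need the shape of low energy functions. Viewing $Q$ as a function of the radius, let $\Phi_x=(E/\rho)^{1/2}Q\big(\sqrt E\operatorname{dist}(\cdot,x)\big)$.

\begin{lemma}\label{lem:shape}
For every $\delta>0$ there is $c>0$ such that, for $E$ large and $1\le L\le2E^3$, the following holds outside an event of probability at most $e^{-(\rho+c)E}$. If $u\in H^1(\T_L)$, $\|u\|=1$ and $\mathcal E_\eps(u)\le-E$, then there is $x\in\T_L$ such that $\min_\pm\|u\pm\Phi_x\|\le\delta$ and
\begin{equation}\label{eq:noise}
\Big|\int\Big(E^{-1}\xi_\eps\big(x+y/\sqrt E\big)+Q^2(y)\Big)g(y)\,dy\Big|\le\delta\|g\|_{C^1}
\end{equation}
for all $g\in C^1_c(B(0,1/\delta))$.
\end{lemma}

\begin{proof}
Take $E'=E$ in \eqref{eq:scaling}. If such a $u$ exists, then $\mathcal A$ holds. By Lemma \ref{lem:rough} we may assume that $\mathcal O_{tx}(\delta')$ holds for some $x$, with $\delta'$ as small as we wish. Then \eqref{eq:BS} gives $\int V_{tx}\tilde u^2\ge(1-\delta')\|\tilde u\|_{H^1}^2$. As $\mu_1(V)=1$ and $\mu_2(V)\le\frac12$, the function $\tilde u/\|\tilde u\|_{H^1}$ is within $C\sqrt{\delta'}$ of $\pm q_{tx}/\|q\|_{H^1}$ in $H^1$. The first claim follows, since $q\to Q$ and $t^2/E\to1$.

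Next, $t^{-2}\xi_\eps(x+\cdot/t)+V=V-t^{-1}\eta(tx+\cdot)$ has $\|\cdot\|_*$ norm at most $\delta'$. Apply \eqref{eq:star} to the test function and to a cutoff equal to one on its support. Since $V\to Q^2$ and $t^2/E\to1$, this gives \eqref{eq:noise}.
\end{proof}

\begin{proposition}\label{prop:meso}
For both boundary conditions, uniformly in $1\le L\le E^3$,
\[
\PP(\Lambda_1(U_L)\le-E)\sim\E N(U_L,-E)\sim L^2n(E).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:compare}, on $\Omega_\eps$,
\begin{equation}\label{eq:implic}
\Lambda_k^\eps\le-E-E^{-1}\ \Longrightarrow\ \Lambda_k\le-E\ \Longrightarrow\ \Lambda_k^\eps\le-E+E^{-1}.
\end{equation}

\emph{The torus.} Here we allow $L\le2E^3$. As $\PP(\Omega_\eps^c)\le L^2e^{-E^2}$, \eqref{eq:moll} gives $\PP(\Lambda_1\le-E)\sim L^2n(E)$. Let $N=N(\T_L,-E)$. We use $N\le CL^2M_\eps^2$ on $\Omega_\eps$, and \eqref{eq:apriori} on its complement, to get
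\[
\E[N;N\ge2]\le CL^2E^4e^{-(\rho+c)E}+CL^3\PP(\Omega_\eps^c)^{1/2}=o(n(E)).
\]

\emph{The square.} Fix a small $\delta>0$ and embed $D_L$ in $\T=\T_{L+\delta}$. By the min-max principle,
\[
\PP(\Lambda_1(D_L)\le-E)\le\E N(D_L,-E)\le\E N(\T,-E)\sim(L+\delta)^2n(E).
\]
For the lower bound, suppose that $\Lambda_1^\eps(\T)\le-E-\delta$ and let $u$ be the normalized ground state. Apply Lemma \ref{lem:shape} with a parameter $\delta'$ much smaller than $\delta^2$. Outside an event of probability $o(n(E))$, there is $x$ with $\int_{B(x,\delta)^c}u^2\le4\delta'^2$. Let $\chi$ be a cutoff supported in $B(x,2\delta)$ and equal to one on $B(x,\delta)$. Then
\[
\mathcal R_\eps(\chi u)=\Lambda_1^\eps(\T)+\frac{\int|\nabla\chi|^2u^2}{\|\chi u\|^2}\le-E-\frac\delta2 .
\]
So $\Lambda_1^\eps(a+D_L)\le-E-\delta/2$ for all $a$ in a subset of $\T$ of area at least $(L-4\delta)^2$. We average over $a$ and use translation invariance, \eqref{eq:moll} and \eqref{eq:implic}. This gives
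\[
\PP(\Lambda_1(D_L)\le-E)\ge(1+o(1))(L-4\delta)^2e^{-\rho\delta}n(E).
\]
Since $L\ge1$ and $\delta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tail}]
By Proposition \ref{prop:meso} we may assume $L\ge E^3$. In the Dirichlet case we embed $D_L$ in $\T_{2L}$. Tile $U_L$ by $m^2$ squares $\square_i$ of side $r=L/m\in[E/2,2E]$. Let $\square_i^-$ and $\square_i^+$ be the concentric open squares of sides $r-1$ and $r+2\sqrt r$. Choose smooth $\chi_i$ supported in $\square_i^+$ with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le C/r$ on $U_L$. The map $u\mapsto(\chi_iu)_i$ is an $L^2$ isometry, and $\sum\mathcal E_{\eps'}(\chi_iu)\le\mathcal E_{\eps'}(u)+Cr^{-1}\|u\|^2$ for every $\eps'$. The min-max principle gives
\[
\Lambda_k^{\eps'}\Big(\bigoplus_i\square_i^+\Big)-\frac Cr\le\Lambda_k^{\eps'}(U_L)\le\Lambda_k^{\eps'}\Big(\bigoplus_i\square_i^-\Big),
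\]
where $\bigoplus$ denotes the direct sum of the Dirichlet operators. Letting $\eps'\to0$, we obtain
\[
\Sigma(E):=\#\{i:\Lambda_1(\square_i^-)\le-E\}\le N(U_L,-E)\le\sum_iN(\square_i^+,-E+C/r).
\]
By Proposition \ref{prop:meso}, both extreme terms have expectation equivalent to $x:=L^2n(E)$. This proves the first claim, and also
\begin{equation}\label{eq:NSigma}
\PP\big(N(U_L,-E)\ne\Sigma(E)\big)=o(x).
\end{equation}
The variable $\Sigma(E)$ is binomial with success probability $o(1)$. Hence $\PP(\Sigma(E)\ge1)=1-e^{-x(1+o(1))}\sim1-e^{-x}$, uniformly in $x>0$. The probability $\PP(\Lambda_1\le-E)$ is at least this quantity and exceeds it by $o(x)$. This proves the second claim when $x$ stays bounded. When $x\to\infty$, the lower bound suffices.
\end{proof}

\subsection{Poisson statistics and localization}

We now prove Theorem \ref{th:poisson}. We use the tiling above with $r\sim a_L$; it is admissible for all $E=a_L+O(1)$.

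\subsubsection*{Eigenvalues}
Let $z_i$ be the centre of $\square_i$. The variables $\Lambda_1(\square_i^-)$ are independent and identically distributed. By Proposition \ref{prop:meso} and \eqref{eq:aL},
\[
m^2\,\PP\big(\rho(\Lambda_1(\square_i^-)+a_L)\le s\big)\to e^s,\qquad s\in\R .
\]
Let $\lambda_1\le\lambda_2\le\cdots$ be their order statistics, attained in the distinct squares $i(1),i(2),\dots$ By the Poisson limit theorem for independent arrays, $(\rho(\lambda_j+a_L),z_{i(j)}/L)_{j\le k}$ has the limit stated in the theorem. By \eqref{eq:NSigma}, with probability tending to one the counting functions of $(\Lambda_j+a_L)$ and $(\lambda_j+a_L)$ agree on any fixed finite grid. Taking the grid long and fine shows that
\begin{equation}\label{eq:close}
\lambda_j-\Lambda_j\to0\quad\text{in probability, for every }j .
\end{equation}

\subsubsection*{Moments}
Take $E_0$ large, so that in particular $(\log n)'\le-\rho/2$ on $[E_0,\infty)$. Theorem \ref{th:tail} gives $\PP(\Lambda_k\le-a_L-s)\le Ce^{-\rho s/2}$ for $s\ge0$. For $E=a_L-s\in[E_0,a_L]$, a tiling adapted to $E$ gives
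\[
\PP(\Lambda_k>-E)\le\PP(\Sigma(E)<k)\le2^k\,\E2^{-\Sigma(E)}\le2^ke^{-L^2n(E)/4}\le2^k\exp(-ce^{\rho s/2}).
\]
In particular, the event $\{\Lambda_k>-E_0\}$ has probability at most $2^ke^{-cL^2}$. On it we use $\Lambda_k\le\Lambda_k(D_1)$, \eqref{eq:apriori} and the Cauchy--Schwarz inequality. So all moments of $\Lambda_k+a_L$ are bounded as $L\to\infty$, and they converge by uniform integrability.

\subsubsection*{Eigenfunctions}
Fix a large $s$ and a small $\delta$. Put $E=a_L-s$ and $\eps=\eps(E)$. We restrict to the event that $\Lambda_1,\dots,\Lambda_{k+1}$ lie in $[-a_L-s,-E-1]$ and are separated by at least $1/s$. Its probability tends to one when $L\to\infty$ and then $s\to\infty$. Below, $o(1)$ tends to zero in probability as $L\to\infty$, uniformly in $\eps'\le\eps$.

We have $L^2=e^{\rho E+O(\log E)}$, so $\Omega_\eps$ holds with probability tending to one. The noise in $\square_i$, once periodized, is a white noise on $\T_r$. Its mollification equals $\xi_\eps$ at distance more than $\eps$ from $\partial\square_i$. Since $m^2e^{-(\rho+c)E}\to0$, we may assume that the conclusion of Lemma \ref{lem:shape} holds for all these tori.

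For $j\le k$, let $u_j$ be the normalized ground state of $\mathscr H_\eps$ on $\square_{i(j)}^-$. By \eqref{eq:compare} and \eqref{eq:close}, $\mathcal E_\eps(u_j)=\Lambda_j+o(1)\le-E$. Hence there is a point $y_k$ at which \eqref{eq:noise} holds and such that, up to sign,
\begin{equation}\label{eq:uk}
\|u_k-\Phi_{y_k}\|\le\delta+o(1).
\end{equation}
The point $y_k$ lies within $O(E^{-1/2})$ of $\square_{i(k)}^-$, which carries $u_k$. So both estimates pass from the small torus to the original domain.

For $\eps'\le\eps$, let $(\varphi_i^{\eps'})$ be an orthonormal eigenbasis of $\mathscr H_{\eps'}$ on $U_L$, and let $\psi_j=e^Su_j/\|e^Su_j\|$. The $\psi_j$ have disjoint supports, so they are orthonormal. By \eqref{eq:rayleigh} and \eqref{eq:compare}, $\mathcal E_{\eps'}(\psi_j)=\Lambda_j^{\eps'}+o(1)$. Expanding in the eigenbasis gives
\[
\frac1{2s}\sum_{i>j}\langle\psi_j,\varphi_i^{\eps'}\rangle^2\le o(1)+3s\sum_{i<j}\langle\psi_j,\varphi_i^{\eps'}\rangle^2 .
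\]
If $\varphi_i^{\eps'}=\pm\psi_i+o(1)$ in $L^2$ for all $i<j$, then the last sum is $o(1)$, and so $\varphi_j^{\eps'}=\pm\psi_j+o(1)$. By induction and \eqref{eq:uk}, up to sign,
\[
\|e^{-S}\varphi_k^{\eps'}-\Phi_{y_k}\|\le2\delta .
\]
After the rescaling $g\mapsto E^{-1/2}g(y_k+\cdot/\sqrt E)$, this difference is bounded in $C^\alpha$ by Lemma \ref{lem:holder}. By interpolation, its supremum is then at most $C\delta^{\alpha/(1+\alpha)}$. We use $\|S\|_\infty\le\eps^{1/3}$ and let $\eps'\to0$ along a subsequence. As $\Lambda_k$ is simple, we find that, up to sign,
\[
\Big\|E^{-1/2}\varphi_k\big(y_k+\cdot/\sqrt E\big)-Q/\sqrt\rho\Big\|_{L^2\cap L^\infty}\le C\delta^{\alpha/(1+\alpha)} .
\]

Since $Q$ is strictly radially decreasing, $\sqrt E\,|x_k-y_k|$ is bounded by a quantity that tends to zero with $\delta$. As $E/a_L\to1$, this proves the convergence of the eigenfunction. It also shows that $(x_k-z_{i(k)})/L\to0$ for every $k$, which with \eqref{eq:close} completes part 1.

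Finally, by \eqref{eq:S}, the distribution $E^{-1}(\xi-\xi_\eps)(y_k+\cdot/\sqrt E)$ is the Laplacian of a function bounded by $\eps^{1/3}$. The convergence of the noise therefore follows from \eqref{eq:noise}. That estimate is uniform in the test function, so we may replace $(y_k,E)$ by $(x_k,a_L)$. \qed

\appendix
\section{A H\"older estimate for the eigenfunctions}

We use the De Giorgi--Nash--Moser estimate in the following form \cite[Chapter 3, \S\S13--14]{LU}. Let $u\in H^1(B(0,2))$ be a weak solution of $-\dv(a\nabla u)+(F_0+\dv F_1)u=0$ in dimension two, with $\frac12\le a\le2$ and $\|F_0\|_4+\|F_1\|_4\le C_0$. Then $\|u\|_{C^\alpha(B(0,1))}\le C\|u\|_{L^2(B(0,2))}$, where $\alpha>0$ and $C$ depend only on $C_0$. By odd reflection of $u$, the estimate also holds up to the boundary of a square with Dirichlet conditions.

\begin{lemma}\label{lem:holder}
There are $\alpha,C>0$ such that the following holds with probability tending to one as $E\to\infty$, uniformly in $1\le L\le e^{\rho E}$. Let $\eps'\le\eps(E)$, let $S$ be as in Proposition \ref{prop:renorm}, and let $\varphi$ be a normalized eigenfunction of $\mathscr H_{\eps'}$ on $U_L$ whose eigenvalue $\Lambda$ satisfies $|\Lambda|\le2E$. Then $u=E^{-1/2}(e^{-S}\varphi)(\cdot/\sqrt E)$ satisfies $\|u\|_{C^\alpha}\le C$.
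\end{lemma}

\begin{proof}
We work on $\Omega_\eps$ and rescale the ambient torus and the noise as in \eqref{eq:scaling}, now with $t=\sqrt E$. Polarizing \eqref{eq:form} shows that
\[
-\dv(a\nabla u)+(F-\eta/t)u=0,\qquad a=e^{2S(\cdot/t)},\qquad F=t^{-2}\big(c_\eps+R-\Lambda e^{2S}\big)(\cdot/t).
\]
Here $[F]\le C$ and $\|u\|\le2$. Write $\eta=G_\ell\eta-\dv\nabla G_\ell\eta$. For a ball $B$ of radius $3$, the variable $\|G_\ell\eta\|_{W^{1,4}(B)}$ has mean $O(\sqrt{\log t})$. It is a $C$-Lipschitz function of $\zeta$ in $L^2$ directions, because $H^2\subset W^{1,4}$. For $C_0$ large, it therefore exceeds $C_0t$ with probability at most $e^{-3\rho t^2}$. A union bound over $O(t^2L^2)$ balls shows that, with probability tending to one, the estimate above applies on every ball of radius $2$ with the same constants.
\end{proof}

For fixed $L$, almost surely $\Omega_\eps$ holds for some $\eps$. The same argument, with random constants, then bounds the H\"older norm of $e^{-S}\varphi_k^{\eps'}$ uniformly in $\eps'$. As $S$ converges uniformly, the eigenfunctions of $\mathscr H$ are continuous.

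\end{document}
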